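\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Eh}{\widehat{\mathbb E}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\sU}{\mathsf U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\dist}{dist}

\title{Learning Polynomial Transformations of Any Degree\\ via a Moment Laplacian}
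\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
High-dimensional data are often generated from a few latent variables by an unknown nonlinear map. We study the recovery of this map when it is a polynomial of fixed degree $\omega$ in $r$ variables. For Gaussian latent variables, Chen, Li, Li and Zhang gave polynomial-time algorithms for smoothed homogeneous maps that are quadratic, or of odd degree and bounded rank. We remove the restrictions on rank, parity and homogeneity. The first four moments of the data define a Laplacian on matrices whose null space reveals the latent coordinates. We compute its spectrum exactly in a normal form and obtain two spectral algorithms. They recover, in polynomial time, every map whose coefficient matrix has full column rank and is well conditioned. This includes smoothed maps with at least $C_\omega r^\omega$ outputs and wide smoothed polynomial networks of any fixed depth. For inhomogeneous maps, the latent distribution need not be known. With additive noise of level $\sigma$, the required sample size grows as $\sigma^8$, and this exponent cannot be lowered under our assumptions.
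\end{abstract}

\section{Introduction}\label{sec:intro}

Latent variable models describe many measurements through a small number of hidden causes. Let $Z\in\R^r$ be a latent vector and let $p:\R^r\to\R^d$ be a polynomial map of degree $\omega\ge2$. We observe $n$ independent copies of
\begin{equation}\label{eqn:model}
Y=p(Z)+\xi,
\end{equation}
where $\xi$ is noise. Neither $p$ nor the latent vectors are available. The goal is to recover them up to a rotation of $\R^r$, with a sample size and a running time that are polynomial in the dimensions.

This problem appears in several fields. In psychometrics, \eqref{eqn:model} is the polynomial factor model \cite{mcdonald}, which is usually made identifiable by assuming that certain known coordinates measure the factors linearly \cite{yalcin}. In machine learning, it is a generative network with polynomial activations \cite{cllz}. In causal representation learning, $p$ is called a polynomial decoder, and recovering $Z$ up to an affine map is the first step toward recovering its causal structure \cite{ahuja}.

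Local methods such as Laplacian eigenmaps \cite{belkin} need small neighborhoods to be populated, and hence a sample size exponential in $r$. Some condition on $p$ is also unavoidable, since inequivalent cubics can push a Gaussian to the same law \cite{grunbaum}. Chen, Li, Li and Zhang \cite{cllz} asked when a polynomial transformation of a Gaussian can be learned efficiently. For noiseless data and smoothed homogeneous maps, they settled two cases by sum-of-squares programming. The first is $\omega=2$ with $r=\widetilde O(\sqrt d)$. The second is odd $\omega$, when every coordinate of $p$ is a sum of $\ell=O(1)$ powers of linear forms and $r=\widetilde O(d^{c/(\omega\ell)})$. Their results extend to rotation-invariant latent laws. They do not cover general cubics, even degrees above two, or inhomogeneous maps. In another direction, \cite{ahuja} shows that a decoder whose coefficient matrix has full column rank is identifiable up to an affine change of $Z$. That argument assumes an exact solution of a noiseless reconstruction problem and gives no efficient algorithm.

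We treat every fixed degree, with no restriction on the ranks of the coordinates of $p$. The model comes in two forms.

\begin{definition}\label{def:cases}
We say that \eqref{eqn:model} is in
\begin{itemize}
\item {\it the affine case}, if $p$ has degree at most $\omega$ and $Z$ has an unknown law with $\E Z=0$ and $\E ZZ^T=I$;
\item {\it the homogeneous case}, if $p$ is homogeneous of degree $\omega$ and $Z\sim\mathcal N(0,I_r)$ with $r\ge2$.
\end{itemize}
\end{definition}

Our method rests on a symmetry. When the coordinates of $p$ span all polynomials of the relevant degree, the signal $p(Z)$ satisfies many quadratic equations, which can be read from its fourth moments. A linear change of the latent variables induces a linear map of the signal that preserves these equations. We measure the failure of a matrix to preserve them by a quadratic form, which we call the moment Laplacian. Its null vectors, applied to the constant function, give exactly the affine functions of $Z$. Thus the latent coordinates can be found by eigenvector computations, provided that the null space is separated from the rest of the spectrum.

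We establish this separation by computing the whole spectrum in a normal form. It has the following consequences.
\begin{itemize}
\item In both cases, every well-conditioned map of full column rank is recovered in polynomial time at rate $n^{-1/2}$ (Theorems \ref{thm:affine} and \ref{thm:hom}).
\item Smoothed polynomial transformations of a Gaussian are learnable in polynomial time for every fixed degree once $d\ge C_\omega r^\omega$. In the low-rank model of \cite{cllz}, the exponent no longer depends on $\ell$. The same conclusion holds for wide networks of any fixed depth (Theorem \ref{thm:smoothed}).
\item The noise may be much larger than the signal, and its law may be unknown if it has four independent blocks. The sample size grows as $\sigma^8$, which is optimal in the affine case (Theorem \ref{thm:lower}).
\end{itemize}
Full column rank forces $d$ to be at least of order $r^\omega$, as in the quadratic theorem of \cite{cllz}. We make no claim for $d\ll r^\omega$, and we do not optimize the polynomial factors in our bounds.

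Several ingredients come from earlier work. Recognizing an algebraic object through its Lie algebra is a known technique in exact computation. It was used for Veronese surfaces in \cite{degraaf} and for polynomial equivalence in \cite{kayal}. Lie PCA \cite{cahill} estimates a Lie algebra spectrally from local tangent spaces. Fitting quadrics from noise-corrected moments appears in \cite{kukush}, and our treatment of unknown noise follows the multi-view method of \cite{anandkumar}. Our contribution is the explicit spectral gap and the resulting stable recovery from four moments in growing dimension.

\section{Methodology: recovery via a moment Laplacian}

\subsection{Data, notations, and whitening}

In the affine case let $X=(1,Z)$ and $m=r+1$. In the homogeneous case let $X=Z$ and $m=r$. The integers $r$ and $\omega$ are known. Let $\cS_k\subset(\R^m)^{\otimes k}$ be the space of symmetric tensors with the Euclidean inner product, and let $P_k$ be the orthogonal projection onto it. Write
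\[
N_k=\dim\cS_k=\binom{m+k-1}{k},\qquad N=N_\omega .
\]
In both cases the signal is
\[
S=p(Z)=AX^{\otimes\omega}
\]
for a linear map $A:\cS_\omega\to\R^d$, the coefficient matrix. We set $\|p\|=\|A\|_F$. Up to factors depending only on $\omega$, this is the Euclidean norm of the monomial coefficients. The error of an estimate $\hat p$ is
\[
\Err(\hat p,p)=\min_{O\in O(r)}\|\hat p\circ O-p\| .
\]
For matrices, $\|\cdot\|$ is the operator norm and $s_{\min}$ is the least singular value. Spaces of matrices carry the Frobenius inner product. For an operator $H$, we write $H^{[k]}$ for the restriction to symmetric tensors of
\[
H\otimes I\otimes\dots\otimes I+\dots+I\otimes\dots\otimes I\otimes H\qquad(k\text{ factors}).
\]
Thus $H^{[k]}x^{\otimes k}=\frac{d}{dt}(e^{tH}x)^{\otimes k}|_{t=0}$, and $D^{[2]}Q=DQ+QD^T$ for symmetric matrices $Q$.

Our algorithms use only estimates of the moments of $S$ of order at most four. These define a linear functional $\Eh$ on polynomials in $S$ of degree at most four. Appendix \ref{sec:moments} explains how to compute $\Eh$ from noisy data.

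The first step is to whiten. If $A$ is injective and $B\in\R^{N\times d}$ satisfies $B\,\E[SS^T]B^T=I$, then
\begin{equation}\label{eqn:white}
y=BS=TX^{\otimes\omega},\qquad \E yy^T=I,\qquad S=\Gamma y,
\end{equation}
where $T=BA$ is invertible and $\Gamma=\E Sy^T$. Every form of degree $\omega$ in $X$ equals $\langle c,y\rangle$ for some $c\in\R^N$. The difficulty is to determine which vector $c$ represents which form.

\subsection{The moment Laplacian for the ideal case}

Suppose first that the moments are exact. Define an operator on symmetric $N\times N$ matrices by
\[
\cM Q=\E\big[(y^TQy)\,yy^T\big].
\]
Its kernel consists of the quadratic equations satisfied by $y$, and its range is the span of the matrices $yy^T$. Let $\Pi$ be the orthogonal projection onto this range. The {\it moment Laplacian} is the positive semidefinite operator $\cL$ on $\R^{N\times N}$ given by
\begin{equation}\label{eqn:laplacian}
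\langle D,\cL D\rangle=\big\|(I-\Pi)D^{[2]}\Pi\big\|_F^2 .
\end{equation}
It measures how fast the flow $\dot y=Dy$ violates the quadratic equations. For $H\in\R^{m\times m}$, the matrix
\[
D_H=TH^{[\omega]}T^{-1}
\]
generates the flow induced by $\dot x=Hx$, so $\cL D_H=0$. We will show that $\fg=\{D_H:H\in\R^{m\times m}\}$ is the entire null space.

To obtain coordinates from $\fg$, we need one pure power. Call a unit vector $e\in\R^N$ an {\it anchor} if $\langle e,y\rangle=a\langle v,X\rangle^\omega$ for a unit vector $v$ and a constant $a>0$. Differentiating along the flow gives
\begin{equation}\label{eqn:tangent}
\langle D_H^Te,y\rangle=a\omega\,\langle v,X\rangle^{\omega-1}\langle v,HX\rangle .
\end{equation}
As $H$ varies, we obtain all linear functions of $X$, multiplied by a common factor.

\subsection{Spectral recovery for the affine case}

In the affine case the constant function is a pure power, with $v=(1,0,\dots,0)$. It is represented by $e=\E y$. The common factor in \eqref{eqn:tangent} is then constant, so the vectors $D_H^Te$ represent the affine functions of $Z$. An orthonormal basis of those orthogonal to $e$ represents the coordinates of $OZ$ for some $O\in O(r)$.

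The monomials in these coordinates are found by regression. Define
\[
W(u)=\E\big[\langle e,y\rangle\langle u,y\rangle\, yy^T\big].
\]
Multiplying by $\langle e,y\rangle y$ and taking expectations shows that
\begin{equation}\label{eqn:mult}
\langle u,y\rangle\langle c,y\rangle=\langle e,y\rangle\langle c',y\rangle
\quad\Longrightarrow\quad W(u)c=W(e)c' .
\end{equation}
To state the output for both cases at once, let $\phi=(\phi_\alpha)$ be the vector of monomials
\begin{equation}\label{eqn:phi}
\phi_\alpha(x)=a\gamma^{|\alpha|}\,x_0^{\omega-|\alpha|}x_1^{\alpha_1}\cdots x_{m-1}^{\alpha_{m-1}},\qquad|\alpha|\le\omega .
\end{equation}
In the affine case, $a=\gamma=1$ and $x_0=1$. In the homogeneous case, $a=((2\omega-1)!!)^{-1/2}$ and $\gamma=\sqrt{2\omega-1}$. The procedure is given in Algorithm \ref{alg:affine}.

\begin{algorithm}[ht]
\caption{Recovery of the map and the latent variables in the affine case.}\label{alg:affine}
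\begin{algorithmic}[1]
\Require Moment estimates $\Eh$, used in place of $\E$ throughout; $r$ and $\omega$
\State Let $V,\Lambda$ contain the top $N$ eigenvectors and eigenvalues of $\Eh SS^T$. Set $B=\Lambda^{-1/2}V^T$, $y=BS$ and $\Gamma=\Eh Sy^T$.
\State Let $\Pi$ project onto the top $N_{2\omega}$ eigenvectors of $\cM$. Form $\cL$ by \eqref{eqn:laplacian}.
\State Let $D_1,\dots,D_{m^2}$ be orthonormal eigenvectors of $\cL$ for its $m^2$ smallest eigenvalues.
\State Set $e=\Eh y/\|\Eh y\|$.
\State Let $U=(u_1,\dots,u_{m-1})$ contain the top $m-1$ orthonormal eigenvectors of
\[
K=\sum\nolimits_k(I-ee^T)D_k^Tee^TD_k(I-ee^T).
\]
\State Set $J_i=W(e)^{-1}W(u_i)$. Let $\Theta$ have rows $(J_1^{\alpha_1}\cdots J_{m-1}^{\alpha_{m-1}}e)^T$, $|\alpha|\le\omega$.
\Ensure The map $\hat p=\Gamma\Theta^{-1}\phi$, the matrix $\hat L=U^TB$, and the estimates $\hat Z_i=\hat LY_i$
\end{algorithmic}
\end{algorithm}

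\subsection{Spectral recovery for the homogeneous case}

In the homogeneous case there is no constant function to serve as an anchor. However, if $H$ is symmetric with a simple top eigenvalue and eigenvector $v$, then the top eigenvector of $D_H^T$ represents a multiple of $\langle v,X\rangle^\omega$. Rotation invariance lets us find the subspace $\fp=\{D_H:H=H^T\}$ as the positive eigenspace of the quadratic form $\tr(D^2)$ on $\fg$. A random element of $\fp$ then supplies an anchor, as in Algorithm \ref{alg:hom}.

\begin{algorithm}[ht]
\caption{Recovery of the map in the homogeneous case.}\label{alg:hom}
\begin{algorithmic}[1]
\Require Moment estimates $\Eh$; $r$ and $\omega$
\State Run Steps 1--3 of Algorithm \ref{alg:affine}. Let $P_\fg$ project onto the span of the $D_k$.
\State Let $P_\fp$ project onto the top $m(m+1)/2$ eigenvectors of $\mathcal J:D\mapsto P_\fg\big((P_\fg D)^T\big)$.
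\State Draw $\Xi\in\R^{N\times N}$ with independent $\mathcal N(0,1)$ entries. Let $e$ be a unit eigenvector of $(P_\fp\Xi)^T$ for the eigenvalue with largest real part. If $\omega$ is even, choose its sign so that $\Eh\langle e,y\rangle>0$.
\State Run Steps 5--6 of Algorithm \ref{alg:affine}.
\Ensure The map $\hat p=\Gamma\Theta^{-1}\phi$
\end{algorithmic}
\end{algorithm}

\begin{remark}
For fixed $\omega$, both algorithms use a number of arithmetic operations polynomial in $n$ and $d$, and a bounded number of eigendecompositions of matrices of size at most $d^2$. Neither has a tuning parameter.
\end{remark}

\section{Theoretical guarantee}

\subsection{Assumptions on the map, the latent law, and the noise}

Our bounds depend on a condition number $\kappa\ge1$, which the algorithms need not know.

\begin{assumption}\label{aspt:map}
For all $F\in\cS_\omega$, we have $\kappa^{-1}\|F\|\le\|AF\|\le\kappa\|F\|$.
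\end{assumption}

This is a quantitative form of the rank condition in \cite{ahuja}. It implies $d\ge N$. Section \ref{sec:smoothed} verifies it for smoothed maps.

\begin{assumption}\label{aspt:latent}
We have $\E\|X\|^{8\omega}\le\kappa$. For $k\in\{\omega,2\omega\}$ and all $F\in\cS_k$, we have $\E\langle F,X^{\otimes k}\rangle^2\ge\kappa^{-1}\|F\|^2$.
\end{assumption}

The second condition says that the latent vector does not itself nearly satisfy an equation of degree $2\omega$. It requires neither a density nor independent coordinates. For Gaussian $Z$, the assumption holds with $\kappa$ polynomial in $r$; see Appendix \ref{sec:proofsmoothed}.

\begin{assumption}\label{aspt:noise}
One of the following holds, and it is known which.
\begin{enumerate}[label=(\alph*)]
\item The noise is $\mathcal N(0,\sigma^2I)$ and independent of $Z$, with $\sigma\ge0$ known.
\item The coordinates are partitioned into four known blocks, and the rows of $A$ in each block satisfy Assumption \ref{aspt:map}. Given $Z$, the four blocks of $\xi$ are independent and have mean zero. Each coordinate satisfies $\E|\xi_j|^8\le\sigma^8$.
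\end{enumerate}
\end{assumption}

Under (b), the noise law is unknown and may depend on $Z$. From now on, $C$ and $c$ denote positive constants that depend only on $\omega$, and $\eta\in(0,1/2)$ is a failure probability.

\subsection{Recovery guarantees for the affine case}

Under Assumptions \ref{aspt:map} and \ref{aspt:latent}, there is a unique matrix $L\in\R^{r\times d}$ such that $LS=Z$ and the rows of $L$ lie in the range of $A$. We first show that four moments determine $p$ and $L$ stably.

\begin{theorem}[Stability in the moments]\label{thm:stable}
Consider the affine case under Assumptions \ref{aspt:map} and \ref{aspt:latent}. Suppose that every moment of $S$ of order at most four is estimated with error at most $\delta\le(d\kappa)^{-C}$. Then there is $O\in O(r)$ such that the output of Algorithm \ref{alg:affine} satisfies
\[
\|\hat p\circ O-p\|+\|\hat L-OL\|\le(d\kappa)^C\delta .
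\]
\end{theorem}

Combined with the moment estimates of Appendix \ref{sec:moments}, this gives the statistical guarantee.

\begin{theorem}\label{thm:affine}
Consider the affine case under Assumptions \ref{aspt:map}--\ref{aspt:noise}, and let $n\ge(d\kappa/\eta)^C(1+\sigma^8)$. With probability at least $1-\eta$, Algorithm \ref{alg:affine} satisfies
\begin{equation}\label{eqn:rate}
\Err(\hat p,p)\le(d\kappa/\eta)^C(1+\sigma^4)\,n^{-1/2}.
\end{equation}
Under Assumption \ref{aspt:noise}(a), on the same event there is $O\in O(r)$ with
\begin{equation}\label{eqn:uniform}
\max_{i\le n}\|\hat Z_i-OZ_i\|\le\frac{\sigma\big(\sqrt r+\sqrt{2\log(3n/\eta)}\big)}{s_{\min}(A)}+(d\kappa/\eta)^C(1+\sigma^5)\,n^{-3/8}.
\end{equation}
\end{theorem}

The map is estimated consistently at every noise level. The first term of \eqref{eqn:uniform} comes from the noise in the individual observation $Y_i$ and does not decrease with $n$. The next result shows that the power of $\sigma$ in the sample size cannot be reduced, even when the latent law is known.

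\begin{theorem}\label{thm:lower}
There are two models in the affine case, with $r=1$, $\omega=2$, $d=3$ and the same latent law, that satisfy Assumptions \ref{aspt:map} and \ref{aspt:latent} with an absolute constant $\kappa$ and have the following property. Under Gaussian noise with $\sigma\ge1$ and $n\le c\sigma^8$, every estimator has $\Err(\hat p,p)\ge c$ with probability at least $1/4$ in one of the two models.
\end{theorem}

\subsection{Recovery guarantees for the homogeneous case}

The random anchor costs only another polynomial factor.

\begin{theorem}\label{thm:hom}
Consider the homogeneous case under Assumptions \ref{aspt:map}--\ref{aspt:noise}, and let $n\ge(d\kappa/\eta)^C(1+\sigma^8)$. With probability at least $1-\eta$, Algorithm \ref{alg:hom} satisfies \eqref{eqn:rate}.
\end{theorem}

\begin{remark}
Other known rotation-invariant latent laws, as allowed in \cite{cllz}, reduce to the Gaussian one. The moments of $S$ of order $k$ are those of the Gaussian model multiplied by $\E\|Z\|^{k\omega}/\E\|g\|^{k\omega}$, where $g\sim\mathcal N(0,I_r)$. One divides by these factors before running Algorithm \ref{alg:hom}.
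\end{remark}

\subsection{Getting the spectral gap: a short guide}

Each step of the algorithms is stable if the eigenspace it selects is separated from the rest of the spectrum. For $\cM$, this follows from Assumption \ref{aspt:latent}. For $\cL$, knowing the null space is not enough, since the next eigenvalue could a priori be exponentially small in $N$.

We conjugate by $T$ to reach a normal form that depends on neither the map nor the latent law. This costs only a fixed power of $\kappa$. The normal form can be diagonalized exactly.

\begin{lemma}\label{lem:spectrum}
Let $\beta_k(j)=\prod_{i=0}^{k-1}\frac{j-i}{j+m+i}$. The space of operators on $\cS_\omega$ has an orthogonal decomposition $\mathcal E_0\oplus\dots\oplus\mathcal E_\omega$, where $\mathcal E_0\oplus\mathcal E_1=\{H^{[\omega]}:H\in\R^{m\times m}\}$ has dimension $m^2$, with the following property. If $D=\sum_kD^k$ with $D^k\in\mathcal E_k$, then
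\[
\big\|(I-P_{2\omega})D^{[2]}P_{2\omega}\big\|_F^2=\sum_{k=0}^\omega\mu_k\|D^k\|_F^2,\qquad
\mu_k=\frac{2N_{2\omega}}{N}\Big(1+\beta_k(\omega)-\frac{2\beta_k(\omega)}{\beta_k(2\omega)}\Big).
\]
Moreover, $\mu_0=\mu_1=0$ and $\omega^{-2}\le\mu_2\le\dots\le\mu_\omega$.
\end{lemma}

The space $\mathcal E_k$ consists of the operators that act essentially on $k$ tensor factors at a time. An operator acting on one factor preserves the symmetry of a tensor of order $2\omega$ when applied to both halves. An operator acting on several factors distinguishes the two halves, and the lemma quantifies this. The decomposition is classical, and the numbers $\beta_k(j)$ are the eigenvalues of the Berezin transform on projective space \cite{zhang}. Appendix \ref{sec:spectrum} gives a direct proof.

\section{Smoothed maps and deep networks}\label{sec:smoothed}

We now return to the question of \cite{cllz}. Let $0<\rho\le1\le R$. In the following models, the vectors $\bar w$ are arbitrary with norm at most $R$, and the vectors $g$ are independent standard Gaussians.
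\begin{enumerate}[label=(\roman*)]
\item {\it Smoothed coefficients.} Start from any map of norm at most $R$ and add independent $\mathcal N(0,\rho^2)$ variables to its monomial coefficients.
\item {\it Smoothed components.} The $j$-th coordinate of $p(Z)$ is $\sum_{i=1}^{\ell}\langle\bar w_{ji}+\rho g_{ji},X\rangle^\omega$, for any $\ell\ge1$.
\item {\it Smoothed networks.} Let $\omega=q^b$, $h^0=X$ and $h^l_j=\langle\bar w_{lj}+\rho g_{lj},h^{l-1}\rangle^q$ for $j\le d_l$ and $l\le b$. The output is $p(Z)=h^b$. In the affine case, a coordinate $1$ may be appended to each hidden layer to allow biases.
\end{enumerate}
Up to the normalization of the perturbations, the models of \cite{cllz} are the homogeneous case of (i) with $\omega=2$, and of (ii) with $\omega$ odd and $\ell$ bounded. Let $\bar d$ be the largest of $d$, $\ell$ and the widths $d_l$, and put $M=\bar dR/(\rho\eta)$.

\begin{theorem}\label{thm:smoothed}
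Let $Z\sim\mathcal N(0,I_r)$, and let $p$ follow (i), (ii) or (iii), in either the affine or the homogeneous case. Suppose $d\ge C(N+\log(1/\eta))$. In (iii), suppose $d_l\ge C(N_{q^l}+\log(1/\eta))$ for every $l$. Then Assumptions \ref{aspt:map} and \ref{aspt:latent} hold with $\kappa=M^C$, with probability at least $1-\eta$.

Consequently, under Assumption \ref{aspt:noise}(a) and for $0<\epsilon\le1$, a sample of size $n\ge M^C(1+\sigma^8)\epsilon^{-2}$ gives
\[
\Err(\hat p,p)\le\epsilon\qquad\text{and}\qquad W_2\big(\mathrm{Law}(\hat p(Z)),\mathrm{Law}(p(Z))\big)\le\epsilon
\]
in polynomial time, with probability at least $1-2\eta$. Here $W_2$ is the Wasserstein distance.
\end{theorem}

In models (i) and (ii), the proof gives $s_{\min}(A)\ge c\rho^\omega\sqrt d$. The first term of \eqref{eqn:uniform} therefore decreases as $d^{-1/2}$ when more coordinates are observed.

\appendix

\section{Moment estimation from noisy data}\label{sec:moments}

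Under Assumption \ref{aspt:noise}(a), we estimate $\E\prod_jS_j^{\alpha_j}$, $|\alpha|\le4$, by the sample mean of
\begin{equation}\label{eqn:hermite}
\prod_j\sigma^{\alpha_j}\mathrm{He}_{\alpha_j}(Y_j/\sigma),
\end{equation}
where $\mathrm{He}_k$ is the monic Hermite polynomial. This expression is a polynomial of degree $|\alpha|$ in $(Y,\sigma)$, so it is also defined for $\sigma=0$. Its conditional mean given $Z$ is $\prod_jS_j^{\alpha_j}$.

Under Assumption \ref{aspt:noise}(b), write $Y^t,S^t,A^t$ for the parts belonging to block $t$. Let $G_k$ be the second moment operator of $X^{\otimes k}$ on $\cS_k$. Assumption \ref{aspt:latent} gives
\begin{equation}\label{eqn:gram}
\kappa^{-1}I\preceq G_k\preceq\kappa I,\qquad k\in\{\omega,2\omega\}.
\end{equation}
For $s\ne t$, the matrix $M_{st}=\E Y^s(Y^t)^T=A^sG_\omega(A^t)^T$ has rank $N$, with nonzero singular values in $[\kappa^{-3},\kappa^3]$. For distinct $s,t,u$, we have $M_{su}M_{tu}^+=A^s(A^t)^+$, where $+$ denotes the pseudoinverse. This matrix sends $S^t$ to $S^s$. Stacking these matrices over $s$, with the identity for $s=t$, gives $\Phi_t$ with $S=\Phi_tS^t$. By conditional independence,
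\begin{equation}\label{eqn:views}
\E S^{\otimes k}=(\Phi_1\otimes\dots\otimes\Phi_k)\,\E[Y^1\otimes\dots\otimes Y^k],\qquad k\le4 .
\end{equation}
We replace all expectations on the right by sample means, truncate each $\hat M_{tu}$ to rank $N$ before taking its pseudoinverse, and symmetrize the result.

\begin{lemma}\label{lem:moments}
Under Assumptions \ref{aspt:map}--\ref{aspt:noise}, let $n\ge(d\kappa/\eta)^C(1+\sigma^8)$. With probability at least $1-\eta$, all these estimates have error at most $(d\kappa/\eta)^C(1+\sigma^4)n^{-1/2}$.
\end{lemma}

\begin{proof}
We have $\E\|S\|^8\le\kappa^9$. Hence each of the $O(d^4)$ sample means has variance at most $C(\kappa^9+\sigma^8)/n$. By Chebyshev's inequality and a union bound, with probability at least $1-\eta$ they all have error at most $\delta=(d\kappa/\eta)^C(1+\sigma^4)n^{-1/2}$. This proves the claim under (a).

Under (b), the rank-$N$ truncation of $\hat M_{tu}$ is within $2d\delta$ of $M_{tu}$. By the condition on $n$, its $N$-th singular value is at least $\kappa^{-3}/2$. Matrices of equal rank satisfy $\|M_1^+-M_2^+\|\le3\|M_1^+\|\|M_2^+\|\|M_1-M_2\|$ \cite{wedin}. So each $\Phi_t$ is estimated within $(d\kappa)^C\delta$. All factors on the right of \eqref{eqn:views} have norm at most $(d\kappa)^C$, which gives the claim.
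\end{proof}

\section{Detailed analysis}

\subsection{Preparation}

We use two standard perturbation bounds.

\begin{lemma}\label{lem:perturb}
Let $H$ be a symmetric matrix.
\begin{enumerate}
\item Suppose its top (or bottom) $k$ eigenvalues are separated from the others by $g>0$. Let $\hat H$ be symmetric with $\|\hat H-H\|\le\epsilon\le g/4$. Then the corresponding spectral projections differ by at most $2\epsilon/g$. Every orthonormal basis of the perturbed eigenspace is within $4\epsilon/g$, in operator norm, of an orthonormal basis of the original one.
\item Suppose its top eigenvalue is simple with gap $g$. Let $D=VHV^{-1}$ with $\|V\|\|V^{-1}\|\le\kappa$, and let $\hat D$ be real with $\|\hat D-D\|\le\epsilon\le g/(4\kappa)$. Then the eigenvalue of $\hat D$ with largest real part is real and simple. Up to sign, its unit eigenvector is within $C\kappa^2\epsilon/g$ of that of $D$.
\end{enumerate}
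\end{lemma}

\begin{proof}
Claim 1 is the Davis--Kahan theorem \cite{davis}, followed by an orthogonal alignment of the bases. For claim 2, write $V^{-1}\hat DV=H+E$ with $\|E\|\le\kappa\epsilon\le g/4$. For $0\le t\le1$, the eigenvalues of $H+tE$ stay within $g/4$ of those of $H$. By continuity, exactly one eigenvalue $\hat\lambda$ of $H+E$ lies within $g/4$ of the top eigenvalue. It has the largest real part, and it is real because $H+E$ is real. Its unit eigenvector $f$ satisfies $(H-\hat\lambda)f=-Ef$. So the component of $f$ orthogonal to the top eigenvector of $H$ has norm at most $2\kappa\epsilon/g$. Applying $V$ and normalizing costs a factor $C\kappa$.
\end{proof}

\subsection{The spectrum in normal form}\label{sec:spectrum}

\begin{proof}[Proof of Lemma \ref{lem:spectrum}]
We extend operators on $\cS_j$ by zero to $(\R^m)^{\otimes j}$.

\textbf{Step 1. The decomposition.}
Let $\partial_i:\cS_j\to\cS_{j-1}$ be $\sqrt j$ times the contraction with the $i$-th basis vector. Its adjoint is $\sqrt j$ times the symmetrized tensor product with that vector. These operators satisfy
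\[
\partial_i\partial_l^*=\partial_l^*\partial_i+\delta_{il},\qquad\sum_i\partial_i^*\partial_i=j\ \text{ on }\cS_j .
\]
For an operator $R$ on $\cS_j$, define
\[
\sU R=\sum_i\partial_i^*R\,\partial_i=(j+1)P_{j+1}(R\otimes I)P_{j+1},\qquad \sU^*R=\sum_i\partial_iR\,\partial_i^* .
\]
The map $\sU^*$ is the adjoint of $\sU$, and $\sU^*R$ is $j$ times the partial trace of $R$ over one factor. The relations above give
\[
\sU^*\sU R=\sum_{i,l}(\partial_l^*\partial_i+\delta_{il})R(\partial_i^*\partial_l+\delta_{il})=\sU\sU^*R+(2j+m)R .
\]
Let $\mathcal H_k$ be the space of operators on $\cS_k$ killed by $\sU^*$, with $\mathcal H_0=\R$. By induction on $t$,
\begin{equation}\label{eqn:ladder}
\sU^*\sU^tR=t(2k+m+t-1)\,\sU^{t-1}R,\qquad R\in\mathcal H_k .
\end{equation}
The orthogonal complement of $\mathcal H_j$ is the range of $\sU$. Hence the spaces $\sU^{j-k}\mathcal H_k$, $0\le k\le j$, span all operators on $\cS_j$, and by \eqref{eqn:ladder} they are mutually orthogonal. Put $\mathcal E_k=\sU^{\omega-k}\mathcal H_k$. Then $\mathcal E_0\oplus\mathcal E_1=\sU^{\omega-1}\R^{m\times m}=\{H^{[\omega]}\}$. This space has dimension $m^2$, since $\sU$ is injective.

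For $R\in\mathcal H_k$ and $j\ge k$, write $R^{(j)}=P_j(R\otimes I^{\otimes(j-k)})P_j=(k!/j!)\,\sU^{j-k}R$. Iterating \eqref{eqn:ladder} gives
\begin{equation}\label{eqn:norms}
\|R^{(j)}\|_F^2=\frac{k!^2\,(j-k)!\,(j+k+m-1)!}{j!^2\,(2k+m-1)!}\|R\|_F^2=\frac{N_j\nu_k}{\beta_k(j)}\|R\|_F^2,\qquad\nu_k=\frac{k!^2(m-1)!}{(2k+m-1)!}.
\end{equation}

\textbf{Step 2. Three traces.}
Write $D=\sum_kD^k$ with $D^k=R_k^{(\omega)}$ and $R_k\in\mathcal H_k$, and let $P=P_{2\omega}$. Since $P$ absorbs permutations of the factors,
\begin{equation}\label{eqn:three}
\|(I-P)D^{[2]}P\|_F^2=2\tr\big[P(D^TD\otimes I)\big]+2\tr\big[P(D^T\otimes D)\big]-4\|P(D\otimes I)P\|_F^2 .
\end{equation}
Because $\sum_i\partial_i\partial_i^*=j+m$ on $\cS_j$, the partial trace of $P_{j+1}$ over one factor is $\frac{j+m}{j+1}P_j=\frac{N_{j+1}}{N_j}P_j$. Therefore
\[
\tr\big[P(D^TD\otimes I)\big]=\frac{N_{2\omega}}N\sum_k\|D^k\|_F^2 .
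\]
The same identity gives
\[
\tr\big[P\big((D^k)^T\otimes D^l\big)\big]=\frac{N_{2\omega}}{N_{k+l}}\tr\big[P_{k+l}(R_k^T\otimes R_l)\big].
\]
Expand $P_{k+l}$ as the average of the $(k+l)!$ permutation operators. The factors form two groups, of sizes $k$ and $l$. A permutation that sends some factor into its own group produces a partial trace of $R_k$ or $R_l$, and so contributes zero. The other permutations exchange the two groups. They exist only if $k=l$, in which case there are $k!^2$ of them and each contributes $\|R_k\|_F^2$. Since $k!^2/((2k)!N_{2k})=\nu_k$, equation \eqref{eqn:norms} yields
\[
\tr\big[P(D^T\otimes D)\big]=N_{2\omega}\sum_k\nu_k\|R_k\|_F^2=\frac{N_{2\omega}}N\sum_k\beta_k(\omega)\|D^k\|_F^2 .
\]
Finally, $P(D\otimes I)P=\sum_kR_k^{(2\omega)}$ is an orthogonal sum. By \eqref{eqn:norms},
\[
\|P(D\otimes I)P\|_F^2=\frac{N_{2\omega}}N\sum_k\frac{\beta_k(\omega)}{\beta_k(2\omega)}\|D^k\|_F^2 .
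\]
Substitution in \eqref{eqn:three} gives the formula for $\mu_k$.

\textbf{Step 3. The gap.}
Let $\theta_k=\beta_k(\omega)/\beta_k(2\omega)$ and $b_k=1+\beta_k(\omega)-2\theta_k$, so that $b_0=0$. For $k<\omega$,
\[
1-\frac{\beta_{k+1}(\omega)}{\beta_k(\omega)}=\frac{m+2k}{\omega+m+k},\qquad
1-\frac{\theta_{k+1}}{\theta_k}=\frac{\omega(m+2k)}{(2\omega-k)(\omega+m+k)} .
\]
Since $\theta_k\ge\beta_k(\omega)$, it follows that
\[
b_{k+1}-b_k=\frac{m+2k}{\omega+m+k}\Big(\frac{2\omega}{2\omega-k}\,\theta_k-\beta_k(\omega)\Big)\ge0 .
\]
Taking $k=0$ and $k=1$ gives
\[
b_1=0,\qquad b_2=\frac{\omega(m+1)(m+2)}{(2\omega-1)(\omega+m)(\omega+m+1)}\ge\frac1{2\omega^2}.
\]
As $N_{2\omega}\ge N$, we obtain $\mu_2\ge\omega^{-2}$.
\end{proof}

\subsection{The algorithms with exact moments}

An {\it exact run} starts from any $B\in\R^{N\times d}$ with $B\,\E[SS^T]B^T=I$ and performs all later computations with $\E$ in place of $\Eh$. Any orthonormal bases of the selected eigenspaces may be used. Assumptions \ref{aspt:map} and \ref{aspt:latent} are in force throughout. Since $TG_\omega T^T=I$, equation \eqref{eqn:gram} gives
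\begin{equation}\label{eqn:T}
\|T\|\le\sqrt\kappa,\qquad\|T^{-1}\|\le\sqrt\kappa,\qquad\|D_H\|_F\le\kappa\|H^{[\omega]}\|_F\le\kappa\omega\sqrt N\|H\| .
\end{equation}

\begin{lemma}\label{lem:gaps}
In an exact run, $\cM$ has rank $N_{2\omega}$ and its nonzero eigenvalues are at least $\kappa^{-3}$. The kernel of $\cL$ is $\fg$, and its nonzero eigenvalues are at least $\omega^{-2}\kappa^{-6}$.
\end{lemma}

\begin{proof}
Identify symmetric operators on $\cS_\omega$ with symmetric elements of $\cS_\omega\otimes\cS_\omega$, a space containing $\cS_{2\omega}$. Let $\cT Q=TQT^T$ and $P=P_{2\omega}$. Then $\|\cT\|,\|\cT^{-1}\|\le\kappa$ and $yy^T=\cT X^{\otimes2\omega}$. Hence $\cM=\cT PG_{2\omega}P\cT^*$. By \eqref{eqn:gram}, its range is $\cT\cS_{2\omega}$ and its nonzero eigenvalues are at least $\kappa^{-3}$.

Let $D=TD_0T^{-1}$, so that $D^{[2]}=\cT D_0^{[2]}\cT^{-1}$. If $D_0=H^{[\omega]}$, then $D_0^{[2]}$ preserves $\cS_{2\omega}$, so $\cL D=0$. For general $D$, use $\cT P=\Pi\cT P$ and $(I-P)\cT^{-1}\Pi=0$ to write
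\[
(I-P)D_0^{[2]}P=(I-P)\cT^{-1}\big[(I-\Pi)D^{[2]}\Pi\big]\cT P .
\]
Lemma \ref{lem:spectrum} and \eqref{eqn:T} now give
\[
\langle D,\cL D\rangle\ge\kappa^{-4}\omega^{-2}\dist(D_0,\mathcal E_0\oplus\mathcal E_1)^2\ge\kappa^{-6}\omega^{-2}\dist(D,\fg)^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:anchor}
An exact run produces a vector $e$ with $T^Te=av^{\otimes\omega}$, where $a$ is as in \eqref{eqn:phi} and $v$ is a unit vector. In the affine case, $v=(1,0,\dots,0)$ and $\|\E y\|=1$. In the homogeneous case, this holds almost surely, and:
\begin{enumerate}
\item the top $m(m+1)/2$ eigenvectors of $\mathcal J$ span $\fp$, with a gap of at least $\kappa^{-2}$;
\item with probability at least $1-\eta$, we have $\|\Xi\|_F\le N\sqrt{2/\eta}$, and the top eigenvalue of $P_\fp\Xi$ has a gap of at least $(N\kappa/\eta)^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the affine case let $c=T^{-T}v^{\otimes\omega}$. Then $\langle c,y\rangle=1$, so $\E y=\E[yy^T]c=c$ and $\|c\|^2=\E\langle c,y\rangle^2=1$.

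Now consider the homogeneous case. For $O\in O(m)$, the matrix $R_O=TO^{\otimes\omega}T^{-1}$ preserves the law of $y$. It is therefore orthogonal. Differentiating shows that the elements of $\fk=\{D_H:H=-H^T\}$ are antisymmetric. If $H$ is symmetric and $H'$ is antisymmetric, then
\[
\tr(D_HD_{H'})=\tr(H^{[\omega]}H'^{[\omega]})=0,\qquad\tr(D_H^2)=\|H^{[\omega]}\|_F^2\ge\kappa^{-2}\|D_H\|_F^2 .
\]
Thus $\fg=\fk\oplus\fp$ is orthogonal both for the Frobenius product and for the form $\langle D,\mathcal JD'\rangle=\tr(DD')$. The operator $\mathcal J$ is $-I$ on $\fk$, zero on $\fg^\perp$, and at least $\kappa^{-2}$ on $\fp$. This proves claim 1.

Write $P_\fp\Xi=D_H$. The symmetric matrix $H$ has density proportional to $\exp(-\|D_H\|_F^2/2)$. Since $D_{OHO^T}=R_OD_HR_O^T$, this quadratic form is invariant under orthogonal conjugation. So it equals $\tau\|H^\circ\|_F^2+\tau'(\tr H)^2$, where $H^\circ$ is the traceless part, and $\tau\le\kappa^2\omega^2N$ by \eqref{eqn:T}. The top gap of $H$ therefore has the law of $\tau^{-1/2}(\lambda_1-\lambda_2)$, where $\lambda_1>\dots>\lambda_m$ are the eigenvalues of a standard Gaussian symmetric matrix. Their density is proportional to $\prod_{i<j}(\lambda_i-\lambda_j)\exp(-\sum_i\lambda_i^2/2)$.

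Let $R=2m/\sqrt\eta$. Markov's inequality gives $\mathbb P(|\lambda_2|>R)\le\eta/4$. Condition on $\lambda_2,\dots,\lambda_m$ with $|\lambda_2|\le R$. The density of $s=\lambda_1-\lambda_2$ is an increasing function times $\exp(-(\lambda_2+s)^2/2)$. On $[0,1/R]$ the latter varies by a factor of at most $\exp(2)<8$. So the conditional probability of $\{s\le t\}$ is at most $8Rt$. Take $t=\eta/(32R)$ and bound $\|\Xi\|_F$ by Markov's inequality. The eigenvalues of $D_H$ are the sums of $\omega$ eigenvalues of $H$, so $D_H$ and $H$ have the same top gap. This proves claim 2.

The top eigenvector of $D_H^T=T^{-T}H^{[\omega]}T^T$ is proportional to $T^{-T}v^{\otimes\omega}$, where $v$ is the top eigenvector of $H$. Since $\E\langle v,X\rangle^{2\omega}=a^{-2}$, we have $T^Te=\pm av^{\otimes\omega}$. For odd $\omega$, we absorb the sign into $v$. For even $\omega$, we have $\E\langle e,y\rangle=\pm a(\omega-1)!!$, and the algorithm selects the plus sign.
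\end{proof}

\begin{lemma}\label{lem:exact}
In an exact run, $K$ has rank $m-1$ and its nonzero eigenvalues are at least $(2\omega\kappa^2N)^{-1}$. Both $\|W(e)^{-1}\|$ and $\|\Theta^{-1}\|$ are at most $C\kappa^3$. There is $O\in O(r)$ such that the output map, composed with $O$, equals $p$. In the affine case, $U^Ty=OZ$.
\end{lemma}

\begin{proof}
Let $v$ be as in Lemma \ref{lem:anchor} and let $x_0=\langle v,X\rangle$. For $w\in\R^m$, define $u(w)\in\R^N$ by
\[
\langle u(w),y\rangle=a\gamma\,x_0^{\omega-1}\langle w,X\rangle .
\]
Then $u(v)=\gamma e$. On $v^\perp$, the map $u$ is an isometry into $e^\perp$. In the affine case this follows from $\E Z=0$ and $\E ZZ^T=I$. In the homogeneous case it follows from the independence of $x_0$ and $\langle w,X\rangle$, and from $a^2\gamma^2\E x_0^{2\omega-2}=1$.

By \eqref{eqn:tangent}, $D_H^Te=(\omega/\gamma)u(H^Tv)$. So the map $\Psi:\fg\to\R^N$ given by $\Psi D=(I-ee^T)D^Te$ has range $u(v^\perp)$. A unit vector $u(w)$ in this range is the image of $D_H$ with $H=(\gamma/\omega)vw^T$, and $\|D_H\|_F\le\kappa\gamma\sqrt N$ by \eqref{eqn:T}. Since $K=\Psi\Psi^*$ and $\gamma^2\le2\omega$, the claims on $K$ follow. Moreover, $u_i=u(w_i)$ for an orthonormal basis $(w_i)$ of $v^\perp$. Put $x_i=\langle w_i,X\rangle$. Then $(x_1,\dots,x_r)=OZ$ in the affine case, and $(x_0,\dots,x_{r-1})=OZ$ in the homogeneous case, for some $O\in O(r)$.

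In the orthonormal coordinates $x_0,\dots,x_{m-1}$, multiplication of a form by $x_0^\omega$ preserves its list of coefficients. Assumption \ref{aspt:latent} and \eqref{eqn:T} therefore give, for every $z\in\R^N$,
\[
z^TW(e)z=a^2\,\E\big(x_0^\omega\langle T^Tz,X^{\otimes\omega}\rangle\big)^2\ge c\kappa^{-1}\|T^Tz\|^2\ge c\kappa^{-2}\|z\|^2 .
\]
For $|\alpha|<\omega$ we have $\langle u_i,y\rangle\phi_\alpha(x)=\langle e,y\rangle\phi_{\alpha'}(x)$, where $\alpha'$ is $\alpha$ with its $i$-th entry increased by one. Also $\langle e,y\rangle=\phi_0(x)$. Induction with \eqref{eqn:mult} shows that $\Theta y=\phi(x)$. Thus $\Theta T$ maps $X^{\otimes\omega}$ to $\phi(x)$, so its singular values lie in $[c,C]$ and $\|\Theta^{-1}\|\le C\sqrt\kappa$. Finally, $S=\Gamma y=\Gamma\Theta^{-1}\phi(x)$ almost surely. By Assumption \ref{aspt:latent}, this is an identity of polynomials.
\end{proof}

\section{Proofs of the main theorems}

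\subsection{Affine case}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Hats denote the quantities computed from $\Eh$. We write $s\lesssim t$ for $s\le(d\kappa)^Ct$. All arrays have size polynomial in $d$, so entrywise, operator and Frobenius norms are equivalent in this sense. We construct an exact run that stays close to the actual one.

\textbf{Step 1. Whitening.}
The matrix $\Sigma=\E SS^T=AG_\omega A^T$ has rank $N$ and nonzero eigenvalues in $[\kappa^{-3},\kappa^3]$. Let $P_A$ project onto the range of $A$. Weyl's inequality and Lemma \ref{lem:perturb} give
\[
\|\hat B\|\lesssim1,\qquad\|\hat B\Sigma\hat B^T-I\|\lesssim\delta,\qquad\|\hat B(I-P_A)\|\lesssim\delta .
\]
Start the exact run from $B=(\hat B\Sigma\hat B^T)^{-1/2}\hat BP_A$. Then $B\Sigma B^T=I$ and $\|\hat B-B\|\lesssim\delta$. Hence $\hat\Gamma$, and the estimated moments of $\hat BS$ of order at most four, are within $\lesssim\delta$ of $\Gamma$ and the true moments of $y=BS$. The latter have size $\lesssim1$.

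\textbf{Step 2. The eigenspaces.}
Lemmas \ref{lem:perturb} and \ref{lem:gaps} give $\|\hat\Pi-\Pi\|\lesssim\delta$. By \eqref{eqn:laplacian}, $\|\hat\cL-\cL\|\lesssim\delta$. The same two lemmas then show that the projections onto the spans of the $\hat D_k$ and of the $D_k$ differ by $\lesssim\delta$. Since $\|\E y\|=1$, we also have $\|\hat e-e\|\lesssim\delta$. The matrix $K$ is a polynomial of bounded degree in $e$ and in the projection onto $\fg$, so $\|\hat K-K\|\lesssim\delta$. By Lemmas \ref{lem:perturb} and \ref{lem:exact}, we can choose the basis $U$ in the exact run so that $\|\hat U-U\|\lesssim\delta$.

\textbf{Step 3. The coefficients.}
It follows that $W(e)$ and each $W(u_i)$ are estimated within $\lesssim\delta$. Since $\|W(e)^{-1}\|\lesssim1$, so is each $J_i$. Each row of $\Theta$ involves at most $\omega$ of these matrices, so $\|\hat\Theta-\Theta\|\lesssim\delta$. Since $\|\Theta^{-1}\|\lesssim1$,
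\[
\|\hat\Gamma\hat\Theta^{-1}-\Gamma\Theta^{-1}\|\lesssim\delta .
\]
Lemma \ref{lem:exact} now gives $\|\hat p\circ O-p\|\lesssim\delta$. It also gives $U^TBS=OZ$. The rows of $U^TB$ lie in the range of $A$, so $U^TB=OL$. Hence $\|\hat L-OL\|\lesssim\delta$. The hypothesis $\delta\le(d\kappa)^{-C}$ ensures the smallness conditions used in each step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Apply Lemma \ref{lem:moments} with $\eta/3$, and then Theorem \ref{thm:stable}. This gives \eqref{eqn:rate} and the same bound for $\|\hat L-OL\|$. Next,
\[
\hat Z_i-OZ_i=(\hat L-OL)Y_i+OL\xi_i .
\]
Markov's inequality gives $\max_i\|Y_i\|\le(3n\E\|Y\|^8/\eta)^{1/8}$ with probability at least $1-\eta/3$. This accounts for the second term of \eqref{eqn:uniform}.

The linear map sending $X^{\otimes\omega}$ to $Z$ has orthogonal rows of norm $\omega^{-1/2}$. The matrix $L$ is its composition with $A^+$, so $\|L\|\le1/s_{\min}(A)$. Under Gaussian noise, concentration and a union bound give
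\[
\max_i\|L\xi_i\|\le\sigma\|L\|\big(\sqrt r+\sqrt{2\log(3n/\eta)}\big)
\]
with probability at least $1-\eta/3$. This is the first term.
\end{proof}

\subsection{Homogeneous case}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Condition on data for which Lemma \ref{lem:moments} holds with $\eta/2$, and let $\delta$ be the resulting error bound. Now let $\lesssim$ hide factors $(d\kappa/\eta)^C$. Construct the exact run as in the proof of Theorem \ref{thm:stable}, using the same $\Xi$ in both runs. The matrix $B$ depends only on the data, so it is independent of $\Xi$.

As before, $\|\hat P_\fg-P_\fg\|\lesssim\delta$. Claim 1 of Lemma \ref{lem:anchor} and Lemma \ref{lem:perturb} give $\|\hat P_\fp-P_\fp\|\lesssim\delta$. Apply claim 2 of Lemma \ref{lem:anchor} with $\eta/2$. On the resulting event, $(\hat P_\fp\Xi)^T$ is within $\lesssim\delta$ of $T^{-T}H^{[\omega]}T^T$, whose top gap is at least $(d\kappa/\eta)^{-C}$. Claim 2 of Lemma \ref{lem:perturb} gives $\|\hat e-e\|\lesssim\delta$ for one choice of the sign of $e$.

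For odd $\omega$, the exact run may use either sign. For even $\omega$, we have $|\E\langle e,y\rangle|=a(\omega-1)!!\ge c$, so the two runs select matching signs. The remaining arguments of Steps 2 and 3 give $\Err(\hat p,p)\lesssim\delta$.
\end{proof}

\subsection{Smoothed maps}\label{sec:proofsmoothed}

\begin{proof}[Proof of Theorem \ref{thm:smoothed}]
\textbf{Step 1. The latent law.}
We have $\E\|X\|^{8\omega}\le Cr^{4\omega}$. Consider a polynomial of degree at most $2\omega$ in $Z$. Its monomial coefficients are obtained from its orthonormal Hermite coefficients by a matrix of size at most $(r+1)^{2\omega}$ with entries bounded by $C$. So Assumption \ref{aspt:latent} holds with $\kappa=(r+1)^C$.

\textbf{Step 2. A small-ball bound.}
We use the method of \cite{koltchinskii}. Let $A_1,\dots,A_d\in\R^N$ be independent, and suppose that $\mathbb P(|\langle A_j,F\rangle|\ge\tau)\ge c_0$ for every $j$ and every unit vector $F$. The sets $\{z:|\langle z,F\rangle|\ge\tau\}$ form a class of VC dimension $O(N)$. By symmetrization and the bounded differences inequality, both of which need only independence, with probability at least $1-\eta$,
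\[
\sup_{\|F\|=1}\Big|\frac1d\sum_j\big(1_{|\langle A_j,F\rangle|\ge\tau}-\mathbb P(|\langle A_j,F\rangle|\ge\tau)\big)\Big|\le C\sqrt{\frac{N+\log(1/\eta)}d}.
\]
If $d\ge Cc_0^{-2}(N+\log(1/\eta))$, the matrix with rows $A_j$ then has least singular value at least $\tau\sqrt{c_0d/2}$.

\textbf{Step 3. The three models.}
A polynomial $f$ of degree at most $\omega$ in Gaussian variables satisfies $\E f^4\le9^\omega(\E f^2)^2$ \cite{janson}. The Paley--Zygmund inequality then gives $\mathbb P(f^2\ge\frac14\E f^2)\ge c$. So it suffices to bound $\E\langle A_j,F\rangle^2$ from below, where $A_j$ is the $j$-th row of $A$.

In (i), this is at least $c\rho^2\|F\|^2$. In (ii), $\langle A_j,F\rangle=\sum_i\langle F,(\bar w_{ji}+\rho g_{ji})^{\otimes\omega}\rangle$. Its Hermite component of degree $\omega$ has second moment $\ell\,\omega!\,\rho^{2\omega}\|F\|^2$. In both models, Step 2 gives $s_{\min}(A)\ge c\rho^\omega\sqrt d$.

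In (iii), write $h^l=A^{(l)}X^{\otimes q^l}$, with $A^{(0)}=I$. For $F\in\cS_{q^l}$,
\[
(A^{(l)}F)_j=\big\langle(A^{(l-1)})^{\otimes q}F,\ (\bar w_{lj}+\rho g_{lj})^{\otimes q}\big\rangle .
\]
The tensor $(A^{(l-1)})^{\otimes q}F$ is symmetric and has norm at least $s_{\min}(A^{(l-1)})^q\|F\|$. Condition on the earlier layers and apply Step 2 in dimension $N_{q^l}$. This gives
\[
s_{\min}(A^{(l)})\ge c\big(\rho\,s_{\min}(A^{(l-1)})\big)^q .
\]
Appending a constant coordinate can only increase $s_{\min}$. Since $b\le\log_2\omega$, we obtain $s_{\min}(A)\ge c\rho^C$.

In all three models, Markov's inequality bounds every Gaussian perturbation by $M^C$, and then $\|A\|\le M^C$. Dividing $\eta$ among these boundedly many events proves the first claim.

\textbf{Step 4. Conclusion.}
The bound on $\Err$ follows from Theorems \ref{thm:affine} and \ref{thm:hom}. Since $OZ$ has the law of $Z$, coupling $\hat p(OZ)$ with $p(Z)$ bounds the Wasserstein distance by $\sqrt\kappa\,\Err(\hat p,p)$. Increasing $C$ absorbs this factor.
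\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
\textbf{Step 1. Two models with the same first three moments.}
Let $h$ take the values $-2,-1,0,1$ with probabilities $\frac1{12},\frac3{12},\frac3{12},\frac5{12}$. Then $\E h=0$, $\E h^2=1$ and $\E h^3=-\frac12$. Let $Z=\pm\sqrt{1+h/2}$ with an independent fair sign. This variable is bounded, has mean zero and variance one, and takes seven values. No nonzero polynomial of degree at most four vanishes on all of them, so Assumption \ref{aspt:latent} holds.

Identify $\R^2$ with $\mathbb C$. Let $\zeta(z)=z+\mathrm i(2z^2-2)$, so that $\zeta(Z)=Z+\mathrm ih$, and set
\[
p_0=(1,\zeta),\qquad p_1=(1,\exp(2\pi\mathrm i/3)\,\zeta).
\]
Both coefficient matrices are invertible. Also $\Err(p_0,p_1)>0$, because $p_1(z)$ is neither $p_0(z)$ nor $p_0(-z)$. By the symmetry of $Z$ and the identity $\E Z^2h=\frac12$,
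\[
\E\zeta=0,\qquad\E\zeta^2=0,\qquad\E\zeta^2\bar\zeta=\mathrm i\,(\E Z^2h+\E h^3)=0 .
\]
So a moment $\E\zeta^j\bar\zeta^k$ with $j+k\le3$ vanishes unless $3$ divides $j-k$. Hence $p_0(Z)$ and $p_1(Z)$ have the same moments up to order three.

\textbf{Step 2. Indistinguishability.}
We use the standard moment-matching bound; see \cite{bandeira}. The first coordinate carries no information and can be dropped. Let $f_0,f_1$ be the densities of the other two noisy coordinates, and let $\varphi$ be the density of $\mathcal N(0,\sigma^2I_2)$. The signals have mean zero and norm at most $3$, so Jensen's inequality gives $f_0\ge\exp(-9/(2\sigma^2))\varphi$. Let $\Delta_k$ be the difference of the $k$-th moment tensors of the two signals. We have
\[
\int\frac{\varphi(y-s)\varphi(y-s')}{\varphi(y)}\,dy=\exp\big(\langle s,s'\rangle/\sigma^2\big).
\]
Expanding the exponential gives, for $\sigma\ge1$,
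\[
\chi^2(f_1\|f_0)\le C\int\frac{(f_1-f_0)^2}{\varphi}=C\sum_{k\ge4}\frac{\|\Delta_k\|^2}{k!\,\sigma^{2k}}\le C\sigma^{-8}.
\]
The Kullback--Leibler divergence between the two laws of the sample is thus at most $Cn\sigma^{-8}$. For $n\le c\sigma^8$, Pinsker's inequality bounds their total variation distance by $1/2$. Since $\Err$ satisfies the triangle inequality, every estimator has error at least $\Err(p_0,p_1)/2$ with probability at least $1/4$ in one of the models.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ahuja} K.~Ahuja, D.~Mahajan, Y.~Wang and Y.~Bengio. Interventional causal representation learning. \emph{ICML}, 2023.

\bibitem{anandkumar} A.~Anandkumar, D.~Hsu and S.~M.~Kakade. A method of moments for mixture models and hidden Markov models. \emph{COLT}, 2012.

\bibitem{bandeira} A.~S.~Bandeira, J.~Niles-Weed and P.~Rigollet. Optimal rates of estimation for multi-reference alignment. \emph{Math. Stat. Learn.} 2 (2019), 25--75.

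\bibitem{belkin} M.~Belkin and P.~Niyogi. Laplacian eigenmaps for dimensionality reduction and data representation. \emph{Neural Comput.} 15 (2003), 1373--1396.

\bibitem{cahill} J.~Cahill, D.~G.~Mixon and H.~Parshall. Lie PCA: density estimation for symmetric manifolds. \emph{Appl. Comput. Harmon. Anal.} 65 (2023).

\bibitem{cllz} S.~Chen, J.~Li, Y.~Li and A.~R.~Zhang. Learning polynomial transformations. arXiv:2204.04209; conference version in \emph{STOC}, 2023.

\bibitem{davis} C.~Davis and W.~M.~Kahan. The rotation of eigenvectors by a perturbation. III. \emph{SIAM J. Numer. Anal.} 7 (1970), 1--46.

\bibitem{degraaf} W.~A.~de Graaf, M.~Harrison, J.~P\'ilnikov\'a and J.~Schicho. A Lie algebra method for rational parametrization of Severi--Brauer surfaces. \emph{J. Algebra} 303 (2006), 514--529.

\bibitem{grunbaum} F.~A.~Gr\"unbaum. Cubic forms in Gaussian variables. \emph{Illinois J. Math.} 19 (1975).

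\bibitem{janson} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{kayal} N.~Kayal. Affine projections of polynomials. \emph{STOC}, 2012.

\bibitem{koltchinskii} V.~Koltchinskii and S.~Mendelson. Bounding the smallest singular value of a random matrix without concentration. \emph{Int. Math. Res. Not.} (2015), 12991--13008.

\bibitem{kukush} A.~Kukush, I.~Markovsky and S.~Van Huffel. Consistent estimation in an implicit quadratic measurement error model. \emph{Comput. Statist. Data Anal.} 47 (2004), 123--147.

\bibitem{mcdonald} R.~P.~McDonald. A general approach to nonlinear factor analysis. \emph{Psychometrika} 27 (1962), 397--415.

\bibitem{wedin} P.-\AA.~Wedin. Perturbation theory for pseudo-inverses. \emph{BIT} 13 (1973), 217--232.

\bibitem{yalcin} I.~Yalcin and Y.~Amemiya. Nonlinear factor analysis as a statistical method. \emph{Statist. Sci.} 16 (2001), 275--294.

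\bibitem{zhang} G.~Zhang. Berezin transform on compact Hermitian symmetric spaces. \emph{Manuscripta Math.} 97 (1998), 371--388.

\end{thebibliography}
\end{document}
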